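# Universality and exact normalization of Liouville first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ξ > 0 we prove that Liouville first passage percolation (LFPP), normalized by the pure power $\varepsilon^{\xi Q-1}$, converges almost surely to a constant multiple of the Liouville quantum gravity (LQG) metric. This holds for a large class of regularizations, including the heat kernel, circle averages and the discrete Gaussian free field. We deduce the conjecture of Ding and Gwynne that $\mathfrak a_\varepsilon\sim c\,\varepsilon^{1-\xi Q}$. We also prove that the critical and supercritical LQG metrics are conformally covariant, for all conformal maps simultaneously.

## 1. Introduction

Let $h$ be the whole-plane Gaussian free field (GFF), with circle averages $h_r(z)$ and $h_1(0)=0$. Fix $\xi>0$. Standard LFPP is the length metric $D_h^\varepsilon$ with density $e^{\xi h*p_{\varepsilon^2/2}}$, where $p$ is the heat kernel. Let $\mathfrak a_\varepsilon$ be the median left-right crossing distance of the unit square. Then $\mathfrak a_\varepsilon=\varepsilon^{1-\xi Q+o(1)}$ for some $Q=Q(\xi)>0$ [DG1]. The cases $Q>2$, $Q=2$ and $Q<2$ are called subcritical, critical and supercritical.

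Metrics may take the value $\infty$. We say that $d_n\to d$ in the *lower semicontinuous (lsc) topology* if $d(z,w)\le\liminf d_n(z_n,w_n)$ whenever $(z_n,w_n)\to(z,w)$, and $d_n(z_n,w_n)\to d(z,w)$ for at least one such sequence.

### 1.1 Previous results

Pfeffer [P, Theorem 1.7], building on [DG1], proved that every sequence $\varepsilon\to0$ has a subsequence along which $\mathfrak a_\varepsilon^{-1}D_h^\varepsilon$ converges almost surely to a weak LQG metric. The convergence holds in the lsc topology and for distances between rational circles and points. The best results known since then are the following.

- **Convergence.** Ding and Gwynne [DG2] proved convergence in probability to the LQG metric $D_h$ for all $\xi$. The subcritical case is due to [DDDF, DFGPS, GM1]. Devlin [De1] proved almost sure convergence for $Q>2$.
- **Normalization.** Ding and Gwynne [DG3] compared $\mathfrak a_\varepsilon^{-1}D_h^\varepsilon$ with $D_h$ up to a constant factor at resolution $\varepsilon^{1-\zeta}$. They showed that $\mathfrak a_\varepsilon=\varepsilon^{1-\xi Q}(\log\frac1\varepsilon)^{O(1)}$ and conjectured that $\mathfrak a_\varepsilon\sim c\,\varepsilon^{1-\xi Q}$. For $Q>2$, [De1] improves the exponent $O(1)$ to $o(1)$.
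- **Conformal covariance.** For $Q>2$ this was proved in [GM3] for a fixed map and in [De2] for all maps simultaneously. For $Q\le2$ it is conjectured in [P] and in [DG2, (1.14)].
- **The discrete GFF.** Ding and Dunlap [DD] obtained subsequential limits for small $\xi$, and Ang [An] compared the discrete and continuum distance exponents. I know of no earlier convergence theorem for this model or for circle-average LFPP.

### 1.2 New results

Write $B_r(X)$ for the open $r$-neighbourhood of $X$, and $B_r=B_r(0)$. Paths are Euclidean-continuous. A *length* is a function $\ell$ from paths to $[0,\infty]$ that vanishes on constant paths, is invariant under reparametrization and reversal, and is additive under concatenation.

Let $\ell(X,Y;V)$ be the infimum of $\ell$ over paths in $V$ from $X$ to $Y$. We omit $V$ when $V=\mathbb C$. The length $e^f\ell$ is obtained by integrating $e^f$ against $\ell$. We write $\ell_h$ for $D_h$-length.

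An *admissible kernel* is a finite signed measure $\rho$ with $\rho(\mathbb C)=1$ such that, for some $\alpha\in(0,1)$,
$$\int|w|^\alpha\,|\rho|(dw)<\infty,\qquad \iint|w-w'|^{-\alpha}\,|\rho|(dw)\,|\rho|(dw')<\infty .$$
The heat kernel and the uniform measure on the unit circle are examples. For a field $g$ put $g^\varepsilon(z)=\int g(z+\varepsilon w)\rho(dw)$. We consider two schemes.

- **Continuum scheme.** Set $\ell_g^\varepsilon(P)=\varepsilon^{\xi Q-1}\int_Pe^{\xi g^\varepsilon(z)}|dz|$.
- **Lattice scheme.** Use the same formula, with $g^\varepsilon$ evaluated at the nearest vertex of $\varepsilon\mathbb Z^2$. Give infinite length to nonconstant paths not contained in the edges of $\varepsilon\mathbb Z^2$. Thus an edge $uv$ has length $\frac12\varepsilon^{\xi Q}(e^{\xi g^\varepsilon(u)}+e^{\xi g^\varepsilon(v)})$.

We abbreviate $\ell^\varepsilon=\ell^\varepsilon_h$. For a suitable admissible kernel, $h^\varepsilon|_{\varepsilon\mathbb Z^2}$ is exactly the whole-plane discrete GFF modulo an additive constant (Section 2.3). In almost sure statements, $\varepsilon\to0$ through all positive reals in the continuum scheme, and through $\varepsilon=1/n$ in the lattice scheme.

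A path $P'$ is an *$s$-shadow* of $P$ if $P'\subset\overline{B_s(P)}$ and corresponding endpoints are within distance $s$. We write
$$\ell_2\preceq_s\ell_1\quad\text{on }W$$
if, for every path $P\subset W$ and every $\eta>0$, some $(s+\eta)$-shadow $P'$ of $P$ satisfies $\ell_2(P')\le\ell_1(P)+\eta$. This compares internal distances in all subdomains of $W$ at once, at resolution $s$.

**Theorem 1.** Fix $\xi>0$, an admissible kernel and either scheme. There is a deterministic $c\in(0,\infty)$ such that for all $\delta,\zeta\in(0,1)$ and $T,p>0$, with probability $1-O(\varepsilon^p)$,
$$\ell^\varepsilon\preceq_{\varepsilon^{1-\zeta}}(1+\delta)\,c\,\ell_h\quad\text{and}\quad c\,\ell_h\preceq_{\varepsilon^{1-\zeta}}(1+\delta)\,\ell^\varepsilon\qquad\text{on }B_T. \tag{1.1}$$
Almost surely, (1.1) holds for all sufficiently small $\varepsilon$.

**Theorem 2.** In the same setting, fix a countable set $S\subset\mathbb C$. Almost surely, the following hold for all bounded continuous $f$ as $\varepsilon\to0$.

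(a) $\ell^\varepsilon_{h+f}(\cdot,\cdot)\to cD_{h+f}$ in the lsc topology.

(b) $\ell^\varepsilon_{h+f}(E,E')\to cD_{h+f}(E,E')$ for all disjoint compact connected sets $E,E'$, each of which either has more than one point or is a point of $S$.

(c) If $Q>2$, the convergence in (a) is locally uniform.

In the lattice scheme, single points in (b) and (c) are rounded to the nearest vertex.

**Theorem 3.** For every $\xi>0$, $\varepsilon^{\xi Q-1}\mathfrak a_\varepsilon$ converges to a limit in $(0,\infty)$.

For the last theorem use the continuum scheme with a smooth radial kernel supported in $B_1$. For a distribution $g$ on an open set $U$, define
$$\mathbf D^U_g(z,w)=c^{-1}\sup_{s>0}\ \inf_{V\Subset U}\ \liminf_{\varepsilon\to0}\ \ell_g^\varepsilon(B_s(z),B_s(w);V).$$

**Theorem 4.** Let $\xi>0$. Almost surely, for all conformal bijections $\phi:U\to U'$ between open subsets of $\mathbb C$, all continuous $f:U'\to\mathbb R$ and all $z,w\in U$,
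$$\mathbf D^U_{(h+f)\circ\phi+Q\log|\phi'|}(z,w)=\mathbf D^{U'}_{h+f}(\phi(z),\phi(w))=(e^{\xi f}\ell_h)(\phi(z),\phi(w);U').$$

The second equality says that $\mathbf D$ is a version of the LQG metric. The first is the coordinate change formula.

Theorems 1 and 3 are new even for the heat kernel in the subcritical phase. We do not compute $c$, and we do not obtain a rate at which $\delta$ may tend to zero with $\varepsilon$.

### 1.3 Method

The main step is a finite-size criterion, Proposition 4.1. If a Lipschitz bound between $\ell^\varepsilon$ and $\ell_h$ holds with high probability at one scale, then it holds at all larger scales with almost the same constant. The loss at step $n$ is $1+O(1/\log K_n)$, where the scale ratios $K_n$ grow doubly exponentially, so the product of the losses converges.

We apply the criterion twice. First it turns a trivial microscopic bound into a uniform bi-Lipschitz comparison, which yields one convergent subsequence. Then it upgrades that subsequence to Theorem 1.

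Several ingredients have precedents.

- Joining paths by circuits in good annuli comes from [GM2, DFGPS, DG3].
- The recursion on pairs of bad boxes is standard in dependent percolation; see for example [Sz].
- Lemma 5.1 combines a rerouting argument like that of [P, Section 2.4] with the compactness principle of [DMN].
- The comparison of kernels under conformal maps follows the strategy of [SW, De2].

## 2. Preliminaries

### 2.1 Quoted results

**(I1) Axioms** [DG2, Theorems 1.3 and 1.8]. The map $g\mapsto D_g$ is a measurable map from distributions to lower semicontinuous metrics. If $g$ is a GFF plus a continuous function, then almost surely:

1. $D_g$ is a length metric.
2. For fixed open $U$, the internal metric on $U$ is a measurable function of $g|_U$.
3. For all continuous $f$, $D_{g+f}$ is obtained by weighting $D_g$-length by $e^{\xi f}$.
4. For fixed $z$, $D_{g(\cdot+z)}=D_g(\cdot+z,\cdot+z)$.

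Also $D_g(r\,\cdot,r\,\cdot)=D_{g(r\cdot)+Q\log r}$ almost surely for fixed $r>0$. The internal distance in a fixed connected open set between two fixed disjoint nondegenerate continua is almost surely finite. Finally, $\mathfrak a_\varepsilon^{-1}D_h^\varepsilon\to D_h$ in probability in the lsc topology.

**(I2) Uniqueness** [DG2, Theorem 1.13]. A *weak LQG metric* is a measurable map satisfying 1–4 and the following tightness condition. For each Euclidean annulus $\mathbb A$, the distances across and around $r\mathbb A$ divided by $r^{\xi Q}e^{\xi h_r(0)}$, and their reciprocals, are tight over $r>0$. The map $D$ is a weak LQG metric, and every weak LQG metric is almost surely a deterministic positive multiple of $D$.

**(I3)** [P, Proposition 1.10 and Lemma 3.12]. Almost surely, the Euclidean metric is continuous with respect to $D_h$, and $D_h(B_R,\partial B_T)\to\infty$ as $T\to\infty$ for each $R$.

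**(I4) Concentric annuli** [GM2, Lemma 3.1]. For each $a>0$ there are $p<1$ and $C$ with the following property. Let $t>0$. Let $E_i$ be events of probability at least $p$, with $E_i$ determined by $h$ modulo constants on $\{4^{-i}t<|z-x|<2\cdot4^{-i}t\}$. Then at least half of $E_1,\dots,E_J$ occur, except with probability $Ce^{-aJ}$.

Lower semicontinuity implies that disjoint compact sets are at positive distance, and that paths of finite length are continuous for the metric. By (I3), the two possible notions of a finite-length path therefore agree.

For $x\in\varepsilon\mathbb Z^2$, the field $\tilde h=h(x+\varepsilon\,\cdot)-h_\varepsilon(x)$ has the law of $h$, and
$$(\ell_h,\ell_h^\varepsilon)(x+\varepsilon P)=\varepsilon^{\xi Q}e^{\xi h_\varepsilon(x)}\,(\ell_{\tilde h},\ell^1_{\tilde h})(P). \tag{2.1}$$
The common factor does not affect the relations $\preceq$.

### 2.2 Gaussian estimates

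Put $\hat\nu(k)=\int e^{ik\cdot w}\nu(dw)$. For $\nu$ of mass zero,
$$\operatorname{Var}(h,\nu)=\frac1{2\pi}\int|\hat\nu(k)|^2|k|^{-2}dk. \tag{2.2}$$
The energy condition on $\rho$ gives
$$\int|\hat\rho(k)|^2|k|^{\alpha-2}dk<\infty. \tag{2.3}$$
For large $M$, let $h^{\varepsilon,M}$ be defined using the truncated kernel $\rho^M=\rho|_{B_M}/\rho(B_M)$. These kernels are admissible uniformly in $M$.

**Lemma 2.1.** The field $h^\varepsilon(z)$ has a version that is continuous in $(z,\varepsilon)$. Moreover:

(a) $\mathbb P\big[\sup_{B_{M^{10}\varepsilon}}|h^\varepsilon-h^{\varepsilon,M}|>M^{-\alpha/8}\big]$ decays faster than any power of $M$, uniformly in $\varepsilon$.

(b) Almost surely, for each $T$, $\sup\{|h^\varepsilon(z)-h^{1/n}(z)|:z\in B_T,\ \frac1{n+1}\le\varepsilon\le\frac1n\}\to0$.

(c) For $a>0$, uniformly in $x\in B_T$ as $t\to0$,
$$\mathbb P\big[h^\varepsilon(z)>a\log(1/\varepsilon)\text{ for some }z\in B_t(x),\ \varepsilon\in[t,2t]\big]\le t^{a^2/2-o(1)}.$$

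*Proof.* We claim that for $\tau\in[\frac12,2]$,
$$\operatorname{Var}\big(h^{\tau\varepsilon}(z+\varepsilon u)-h^\varepsilon(z)\big)\le C(|u|+|\tau-1|)^{\alpha/2},\qquad \operatorname{Var}\big(h^\varepsilon(z)-h^{\varepsilon,M}(z)\big)\le CM^{-\alpha/2}.$$
By scaling take $\varepsilon=1$ and $z=0$. Let $\eta$ be $(|u|+|\tau-1|)^{\alpha/2}$ in the first case and $M^{-\alpha/2}$ in the second. Each variance has the form (2.2) with $\int|\hat\nu|^2|k|^{\alpha-2}dk\le C$. The moment condition and the bound $|e^{it}-1|\le2|t|^{\alpha/2}$ give $|\hat\nu(k)|\le C\eta|k|^{\alpha/2}$. Splitting the integral at $|k|=\eta^{-1/\alpha}$ proves the claim.

The first bound gives continuity, and it holds uniformly for the kernels $\rho^M$. Consider a centred Gaussian field on a unit cube with such increments and with variance at most $\sigma^2\le1$. By Dudley's bound, its supremum norm has mean $O(\sigma\sqrt{\log(2/\sigma)})$. Parts (a) and (b) now follow from the Borell–TIS inequality, a union bound over polynomially many rescaled cubes, and Borel–Cantelli.

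For (c), note that $h^\varepsilon(z)-h_\varepsilon(z)$ has constant variance. Hence $\operatorname{Var}h^\varepsilon(z)=(1+o(1))\log(1/\varepsilon)$, and Borell–TIS applies again. ∎

**Lemma 2.2.** Let $E$ and $E'$ be determined by $h$ modulo constants on $B_r(x)$ and on $B_r(x')$ respectively, where $|x-x'|\ge4r$. Then $\mathbb P[E\cap E']\le(\mathbb P[E]\,\mathbb P[E'])^{3/4}$.

*Proof.* Take $x=0$ and $r=1$. Let $u,v$ be real mean-zero test functions supported in $B_1$ and in $\{|w|>3\}$ respectively. Put $a_n=\int u(z)z^n\,dz$ and $b_n=\int v(w)w^{-n}\,dw$. Expanding the logarithm gives
$$\operatorname{Cov}((h,u),(h,v))=\operatorname{Re}\sum_{n\ge1}a_nb_n/n.$$
On the unit disc, $-\log|z-w|$ is the sum of the Dirichlet Green's function, which is positive definite, and $-\log|1-z\bar w|$. Hence $\operatorname{Var}(h,u)\ge\sum|a_n|^2/n$. The inversion $w\mapsto3/w$ gives in the same way $\operatorname{Var}(h,v)\ge\sum9^n|b_n|^2/n$.

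So the two Gaussian spaces have maximal correlation at most $1/3$. Nelson's hypercontractivity theorem [J, Chapter 5] then says that conditional expectation from one to the other is a contraction from $L^{4/3}$ to $L^4$. Hölder's inequality finishes the proof. ∎

### 2.3 The discrete GFF

Let $\omega(k)=4\sin^2(k_1/2)+4\sin^2(k_2/2)$. Choose a smooth even $\chi\ge0$, compactly supported in $(-2\pi,2\pi)^2$, with $\sum_{m\in\mathbb Z^2}\chi(k+2\pi m)^2=1$. Define
$$\hat\rho(k)=\chi(k)\,|k|/\sqrt{\omega(k)}.$$
This function is real, even and compactly supported. It equals $1$ at $0$ and has bounded weak second derivatives. So $\rho$ has a bounded real density with $\int(1+|w|^4)\rho(w)^2dw<\infty$. By Cauchy–Schwarz, $\rho$ is admissible with $\alpha=1/2$.

For finitely supported $(a_v)_{v\in\mathbb Z^2}$ with sum zero, (2.2) gives
$$\operatorname{Var}\sum_va_vh^\varepsilon(\varepsilon v)=\frac1{2\pi}\int_{[-\pi,\pi]^2}\frac{|\hat a(k)|^2}{\omega(k)}\,dk=2\pi\langle a,(-\Delta_{\mathbb Z^2})^{-1}a\rangle .$$
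This is the covariance of the discrete GFF.

## 3. Circuits and path surgery

Each construction below uses finitely many shadows and near-minimal paths, and its geometric inequalities have slack. We therefore suppress the arbitrarily small errors $\eta$.

For open $W$, the relation $\ell_2\preceq_s\ell_1$ on $W$ is equivalent to the countably many inequalities
$$\ell_2(B_s(X),B_s(Y);B_s(V))\le\ell_1(X,Y;V),$$
where $X,Y\subset V\subset W$ are finite unions of rational open discs. It is therefore an event, determined by the lengths in $B_s(W)$.

Given $s$ and $T$, consider the open squares of side $s/4$ that are centred in $(s/8)\mathbb Z^2$ and meet $B_T$. A *test triple* $(X,Y,V)$ consists of two such squares with disjoint closures, and a connected union $V\supset X\cup Y$ of such squares. There are finitely many test triples. By (I1), almost surely
$$0<\ell_h(\bar X,\bar Y;\bar V)\le\ell_h(X,Y;V)<\infty. \tag{3.1}$$

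**Lemma 3.1.** If $\ell_2(\bar X,\bar Y;\bar V)\le\ell_1(X,Y;V)$ for all test triples, then $\ell_2\preceq_s\ell_1$ on $B_T$.

*Proof.* If the endpoints of $P$ are within distance $s$, use a constant path. Otherwise let $X,Y$ be squares containing the endpoints, and let $V$ be the union of the squares meeting $P$. Every path from $\bar X$ to $\bar Y$ in $\bar V$ is an $s$-shadow of $P$. ∎

### 3.1 Regular annuli

Let $\mathbb A(x,t)=\{t\le|z-x|\le2t\}$. A *circuit* is a closed path in this annulus with nonzero winding number about $x$. It meets every connected set that meets both $\overline{B_t(x)}$ and $\mathbb C\setminus B_{2t}(x)$. Let $\ell(\text{around})$ be the infimal length of a circuit. Let $\ell(\text{across})$ be the infimal length of a path joining the two boundary circles.

Take the four segments $[-1.3,1.3]\times\{\pm1.2\}$ and $\{\pm1.2\}\times[-1.3,1.3]$, and map them by $z\mapsto x+tz$. Summing over the four images $[a,b]$, put
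$$H(x,t)=\sum\ell_h\big(B_{t/100}(a),B_{t/100}(b);B_{t/100}([a,b])\big).$$
Call $\mathbb A(x,t)$ *$A$-regular* if
$$H(x,t)\le A\,\ell_h(\partial B_{1.1t}(x),\partial B_{1.9t}(x)).$$

**Lemma 3.2.** Let $s\le t/100$, and suppose that $\ell_2\preceq_sL\ell_h$ on $\mathbb A(x,t)$. Then $\ell_2(\text{around})\le LH(x,t)$. If in addition the annulus is $A$-regular and $L\ell_h\preceq_s\ell_1$ on it, then $\ell_2(\text{around})\le A\,\ell_1(\text{across})$.

*Proof.* Shadows of the four paths defining $H$ are $t/25$-shadows of the segments. Near each corner, a horizontal one and a vertical one cross the same small square in perpendicular directions, so they meet. The subpaths between the meeting points form a circuit. This proves the first assertion.

For the second, an $s$-shadow of a crossing of $\mathbb A(x,t)$ joins $\partial B_{1.1t}(x)$ to $\partial B_{1.9t}(x)$. Hence $LH(x,t)\le A\,\ell_1(\text{across})$. ∎

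Let $K\ge10^4$. Call a set $W$ *$(s,K,A)$-regular* if, for every $x\in s\mathbb Z^2$ within distance $s$ of $W$, at least $\frac14\log K$ of the disjoint annuli
$$\mathbb A(x,t),\qquad t=100s\,4^i\le Ks/100,\quad i=0,1,\dots,$$
are $A$-regular.

**Lemma 3.3.** For each $q$ there is $A(q)$ such that for all large $K$ and all $R\ge s>0$,
$$\mathbb P[B_R\text{ is not }(s,K,A(q))\text{-regular}]\le(R/s)^2K^{-q}.$$

*Proof.* By (I1), regularity of an annulus is determined by $h$ modulo constants in its interior. Its probability does not depend on $(x,t)$ and tends to $1$ as $A\to\infty$. For each centre there are $J=\log_4K-O(1)$ annuli, and $J/2\ge\frac14\log K$ for large $K$. Apply (I4) with $a$ large, and take a union bound over the centres. ∎

Put $A_0=A(7)$, and let $\mathcal R_j$ be the event that $B_j$ is $(4^{-j},2^j,A_0)$-regular. Then $\mathbb P[\mathcal R_j^c]\le4^{-j}$ for large $j$. So almost surely $\mathcal R_j$ holds for all large $j$.

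### 3.2 Surgery

**Lemma 3.4.** Put $r=Ks$ and $\kappa=1+8A/\log K$. Suppose that on $B_{2r}(W)$ one of the lengths $\ell_1,\ell_2$ equals $e^f\ell_h$, where $f$ is continuous and $|f(z)-f(z')|\le\log2$ for $|z-z'|\le r$.

(a) *Gluing.* Suppose that $W$ is $(s,K,A)$-regular and that $\ell_2\preceq_s\ell_1$ on $\overline{B_r(z)}$ for every $z\in W$. Then $\ell_2\preceq_{2r}\kappa\ell_1$ on $W$.

(b) *Removal.* Suppose that $\{y\}$ is $(s,K,A)$-regular and that $\ell_2\preceq_s\ell_1$ on $B_r(W)\setminus B_s(y)$. Then $\ell_2\preceq_{2r}\kappa\ell_1$ on $W$.

*Proof.* Consider one of the regular annuli, and suppose that $\ell_2\preceq_s\ell_1$ on it. Choose $L$ with $L/2\le e^f\le L$ on its $2s$-neighbourhood. Whichever length equals $e^f\ell_h$, we have $\ell_2\preceq_sL\ell_h$ and $L\ell_h\preceq_s2\ell_1$ on the annulus. Lemma 3.2 gives $\ell_2(\text{around})\le2A\,\ell_1(\text{across})$.

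If a path $P$ crosses at least $\frac14\log K$ disjoint annuli of this kind, one of them has $\ell_1(\text{across})\le4\ell_1(P)/\log K$. That annulus contains a circuit $\gamma$ with
$$\ell_2(\gamma)\le(\kappa-1)\,\ell_1(P). \tag{3.2}$$

(a) Let $P\subset W$ start at $z_0$. Let $z_i$ be the first point of $P$ after $z_{i-1}$ at distance $r$ from $z_{i-1}$. This gives pieces $P_1,\dots,P_m$ and a remainder inside $B_r(z_m)$, which we discard. If $m=0$, use a constant path.

Otherwise choose $s$-shadows $P_i'$ with $\ell_2(P_i')\le\ell_1(P_i)$. For $1\le i<m$, choose $x_i\in s\mathbb Z^2$ within distance $s$ of $z_i$. The regular annuli about $x_i$ lie in $B_{r/4}(z_i)\setminus B_{99s}(z_i)$, and $P_i$ crosses all of them. So (3.2) provides a circuit $\gamma_i$ with $\ell_2(\gamma_i)\le(\kappa-1)\ell_1(P_i)$.

Both $P_i'$ and $P_{i+1}'$ meet $\gamma_i$. Following a subpath of each of $P_1',\gamma_1,P_2',\dots,P_m'$ gives a $2r$-shadow of $P$ of $\ell_2$-length at most $\kappa\ell_1(P)$.

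(b) We may assume that $P$ meets $B_s(y)$. If both endpoints lie in $B_{r/2}(y)$, use a constant path. If exactly one does, use a shadow of the part of $P$ from the other endpoint to its first visit to $\partial B_s(y)$.

If neither does, let $P_1$ be the part of $P$ before its first visit to $\partial B_s(y)$, and let $P_2$ be the part after its last visit. The regular annuli about a grid point within distance $s$ of $y$ lie in $B_r(W)\setminus B_s(y)$, and $P_1$ crosses them. The circuit from (3.2) joins shadows of $P_1$ and $P_2$. ∎

The loss $\kappa$ does not depend on the size of the Lipschitz constant being propagated, because that constant can be absorbed into $\ell_1$.

### 3.3 Small circuits

A point $z$ is *nonsingular* if $D_h(z,w)<\infty$ for some $w\neq z$.

**Lemma 3.5.** Almost surely, for every nonsingular $z$ and every $\eta>0$, there is an annulus $\mathbb A(x,t)\subset B_\eta(z)$ with $|x-z|\le t/100$ and $H(x,t)\le\eta$. In particular $\ell_h(\text{around})\le\eta$. If $\ell_n\preceq_{s_n}\Lambda\ell_h$ on $B_\eta(z)$ with $s_n\to0$, then $\ell_n(\text{around})\le\Lambda\eta$ for large $n$.

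*Proof.* Fix a nonconstant path $P$ of finite $\ell_h$-length starting at $z$. For large $j$, it crosses all the regular annuli supplied by $\mathcal R_j$ about the grid point nearest to $z$. One of them has $H\le4A_0\ell_h(P)/(j\log2)$. Take $j$ large and apply Lemma 3.2. ∎

Write $\ell_n\Rightarrow\ell$ on an open set $U$ if the following holds. For all compact $W\subset U$ and all $s,\delta>0$, eventually $\ell_n\preceq_s(1+\delta)\ell$ and $\ell\preceq_s(1+\delta)\ell_n$ on $W$. We use the same notation for families indexed by $\varepsilon$.

**Lemma 3.6.** Almost surely the following holds. Suppose that $\ell_n\Rightarrow\ell$ on $U$, and that $\ell$ is within constant factors of $\ell_h$ on each compact subset of $U$. Then for all $z,w\in U$,
$$\sup_{s>0}\inf_{V\Subset U}\liminf_n\ell_n(B_s(z),B_s(w);V)=\ell(z,w;U). \tag{3.3}$$

*Proof.* Shadowing a path from $z$ to $w$ gives "$\le$". Shadowing in the other direction bounds the left side below by $m=\sup_s\ell(B_s(z),B_s(w);U)$. We may assume that $m<\infty$ and $z\ne w$. Lower semicontinuity of $D_h$ then shows that $z$ and $w$ are nonsingular.

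Choose a nonconstant path from $z$ in $U$ of $\ell$-length less than $\eta$. By Lemma 3.5, it crosses a small circuit about $z$ of $\ell$-length less than $\eta$. Do the same at $w$. For small $s$, every path from $B_s(z)$ to $B_s(w)$ meets both circuits. Hence $\ell(z,w;U)\le m+4\eta$. ∎

## 4. The finite-size criterion

Let $(\ell_1,\ell_2)$ be either $(\ell_h,\ell^\varepsilon)$ or $(\ell^\varepsilon,\ell_h)$. With $\varepsilon=1$, define
$$\pi(s,K,L)=\mathbb P[\ell_2\preceq_sL\ell_1\text{ fails on }B_{3Ks}].$$

**Proposition 4.1.** For every $q\ge60$ and $\delta>0$ there is $K_0$ with the following property. Suppose that $\pi(s_0,K_0,L_0)\le K_0^{-q}$ for some $s_0\ge1$ and $L_0>0$. Then for all $T$ and all $\zeta\in(0,1)$,
$$\mathbb P\big[\ell_2\preceq_{\varepsilon^{1-\zeta}}(1+\delta)L_0\,\ell_1\text{ on }B_T\big]\ge1-O(\varepsilon^{q\zeta/17-2}).$$

*Proof.* Let $A=A(2q)$, and define
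$$K_{n+1}=K_n^{5/4},\qquad s_{n+1}=K_n^3s_n,\qquad r_n=K_ns_n,$$
$$\kappa_n=1+\frac{8A}{\log K_n},\qquad L_{n+1}=\kappa_n^3L_n.$$
For $K_0$ large, $L_n\le L_0e^{120A/\log K_0}\le(1+\delta)L_0$ for all $n$. None of our requirements on $K_0$ will depend on $s_0$ or $L_0$.

Working with $\varepsilon=1$, we prove by induction that
$$\pi(s_n,K_n,L_n)\le K_n^{-q}. \tag{4.1}$$
Assume (4.1), drop the index $n$, and put $R=r_{n+1}=K^{13/4}r$.

*Step 1: localization.* Let $(\hat\ell_1,\hat\ell_2)$ be the same pair of lengths, with the kernel truncated at $M=r\ge K$. Let $\mathcal E$ be the event that $|h^1-h^{1,M}|\le M^{-\alpha/8}$ on $B_{M^{10}}\supset B_{7R}$. By Lemma 2.1(a), $\mathbb P[\mathcal E^c]\le K^{-2q}$. On $\mathcal E$, truncation changes LFPP lengths in $B_{6R}$ by a factor of at most $e^{\xi K^{-\alpha/8}}\le\sqrt\kappa$.

Let $\mathcal X=\lfloor r\rfloor\mathbb Z^2\cap B_{5R}$, so that $|\mathcal X|^2\le CK^{13}$. Call $x\in\mathcal X$ *bad* if $\hat\ell_2\preceq_s\sqrt\kappa L\hat\ell_1$ fails on $B_{3r}(x)$. By (2.1) and (4.1), this has probability at most $K^{-q}+\mathbb P[\mathcal E^c]\le2K^{-q}$. It is determined by $h$ modulo constants on $B_{5r}(x)$, since adding a constant multiplies both lengths by the same factor.

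*Step 2: a likely event.* Consider the event that

- $\mathcal E$ holds;
- no two bad points are at distance $20r$ or more;
- $B_{5R}$ is both $(s,K,A)$-regular and $(21r,K,A)$-regular.

By Lemmas 2.2 and 3.3, its complement has probability at most
$$K^{-2q}+CK^{13}(2K^{-q})^{3/2}+CK^{17/2-2q}\le K^{-5q/4}=K_{n+1}^{-q}.$$
Here we used that $q/4>13$ and that $K_0$ is large.

*Step 3: surgery.* On this event, choose $y\in\mathcal X$ so that all bad points lie in $B_{20r}(y)$. Put $W=B_{4R}\setminus B_{21r}(y)$. Every $z\in W$ is within distance $r$ of a point of $\mathcal X$ that is not bad. Hence $\ell_2\preceq_s\kappa L\ell_1$ on $\overline{B_r(z)}$. Lemma 3.4(a) gives
$$\ell_2\preceq_{2r}\kappa^2L\ell_1\quad\text{on }W.$$
Now apply Lemma 3.4(b) to $B_{3R}$, with $21r$ in place of $s$. This is allowed because $21Kr\le R$. We obtain
$$\ell_2\preceq_{42Kr}\kappa^3L\ell_1\quad\text{on }B_{3R}.$$
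Since $42Kr\le s_{n+1}$, this proves (4.1) for $n+1$.

*Step 4: rescaling.* By induction $s_n\le s_0K_n^{12}$, and so $r_{n+1}\le s_0K_n^{17}$. Given small $\varepsilon$, take the largest $n$ with $2r_n\le\varepsilon^{-\zeta}$. Then $K_n\ge(\varepsilon^{-\zeta}/2s_0)^{1/17}$.

Apply (2.1) and (4.1) at the $O(\varepsilon^{-2})$ points of $\varepsilon\mathbb Z^2\cap B_{T+1}$, and use Lemma 3.3. Except with probability $O(\varepsilon^{-2}K_n^{-q})$, the hypotheses of Lemma 3.4(a) hold on $B_T$ for $L_n\ell_1$ and $\ell_2$, with $s=\varepsilon s_n$ and $K=K_n$. Thus $\ell_2\preceq_{2\varepsilon r_n}L_{n+1}\ell_1$ on $B_T$. ∎

**Corollary 4.2.** There is a constant $\Lambda$ such that for each $T$, with probability $1-O(\varepsilon)$,
$$\ell^\varepsilon\preceq_{\sqrt\varepsilon}\Lambda\ell_h\quad\text{and}\quad\ell_h\preceq_{\sqrt\varepsilon}\Lambda\ell^\varepsilon\qquad\text{on }B_T. \tag{4.2}$$

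*Proof.* Take $q=102$, $\delta=1$, $\zeta=1/2$ and $s_0=80$. For every test triple at resolution $80$, the $\ell^1$-distances are almost surely positive and finite in both schemes. By (3.1) and Lemma 3.1, $\pi(80,K_0,L)\to0$ as $L\to\infty$, for both orders of the pair. Apply Proposition 4.1. ∎

## 5. One convergent subsequence

**Lemma 5.1.** Let $O,O'\subset B_T$ be disjoint closed discs of positive radius, and put $F_\varepsilon=\log\ell^\varepsilon(O,O'\cup\partial B_T)$. Every sequence $\varepsilon\to0$ has a subsequence along which $F_\varepsilon$ converges almost surely to a finite limit.

*Proof.* Let $P\subset\overline{B_T}$ be a minimizing path, and let $\mu$ be its $\ell^\varepsilon$-length measure, normalized to have mass one.

*Step 1: $\mu$ is spread out.* Let $s=4^{-j}\ge\sqrt\varepsilon$ with $j$ large. With probability $1-O(s)$, both $\mathcal R_j$ and (4.2) on $B_{T+1}$ hold. By Lemma 3.2, each regular annulus $\mathbb A(x,t)\subset B_{T+1}$ from $\mathcal R_j$ then satisfies
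$$\ell^\varepsilon(\text{around})\le A'\ell^\varepsilon(\text{across}),\qquad A'=A_0\Lambda^2.$$

Suppose that $P$ meets $B_t(x)$. Let $a$ and $b$ be its first and last times in $\overline{B_t(x)}$. Any circuit in the annulus meets the connected set $O\cup P[0,a]$. It also meets the union of $P[b,1]$ with the component of $O'\cup\partial B_T$ on which $P$ ends. Rerouting along the circuit and using minimality gives $\ell^\varepsilon(P[a,b])\le\ell^\varepsilon(\text{around})$.

Since $P$ crosses the annulus, $\mu(B_t(x))\le A'\mu(\mathbb A(x,t))$. Hence
$$\mu(B_t(x))\le\frac{A'}{1+A'}\,\mu(B_{4t}(x)).$$
Iterating over the regular annuli gives $\mu(B_{100s}(x))\le s^\beta$ for all $x\in s\mathbb Z^2$, with a constant $\beta\in(0,1)$.

In the lattice scheme, now replace $\mu$ by its image under the nearest-vertex map. In both schemes, $m(s)=\sup_z\mu(B_s(z))$ satisfies
$$\mathbb E\,m(s)\le C\max(s,\sqrt\varepsilon)^\beta\qquad(s>0). \tag{5.1}$$

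*Step 2: the gradient.* Let $\mathcal H$ be the Gaussian Hilbert space of $h$. The variable $F_\varepsilon$ is a $\xi$-Lipschitz function of $h^\varepsilon|_{B_{T+1}}$ in the supremum norm. It therefore has a Malliavin gradient $\nabla F_\varepsilon\in L^2(\mathbb P;\mathcal H)$.

Adding $tu$ to $h^\varepsilon$ increases $F_\varepsilon$ by at most $\log\int e^{\xi tu}d\mu$. Using both signs of $t$, the directional derivative equals $\xi\int u\,d\mu$ whenever it exists. Hence almost surely $\nabla F_\varepsilon=\xi\int e_z\,\mu(dz)$, where $e_z\in\mathcal H$ is the vector $h^\varepsilon(z)$.

By (2.2), $\mathcal H$ embeds isometrically in $L^2(dk/2\pi|k|^2)$. Under this embedding $\nabla F_\varepsilon/\xi$ becomes
$$u_\varepsilon(k)=\hat\mu(k)\hat\rho(\varepsilon k)-\hat\sigma(k),$$
where $\sigma$ is the uniform measure on the unit circle. These functions vanish at $0$ and are uniformly $\alpha$-Hölder. For fixed $R$, the functions $u_\varepsilon1_{|k|\le R}$ therefore lie in a deterministic compact subset of $L^2(dk/|k|^2)$.

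For high frequencies, use
$$\int_{|k|\le1/s}|\hat\mu|^2dk\le C\int|\hat\mu|^2e^{-s^2|k|^2/2}dk=\frac{C'}{s^2}\iint e^{-|z-w|^2/2s^2}\mu(dz)\mu(dw)\le\frac{C''m(s)}{s^2}.$$
Sum this over dyadic shells in $R\le|k|\le\varepsilon^{-2}$ using (5.1), and apply (2.3) on $|k|>\varepsilon^{-2}$. This gives
$$\mathbb E\int_{|k|>R}|\hat\mu(k)\hat\rho(\varepsilon k)|^2\frac{dk}{|k|^2}\le C\big(R^{-\beta}+\varepsilon^{\beta/2}\log(1/\varepsilon)+\varepsilon^\alpha\big).$$
The corresponding tail integral for $\hat\sigma$ also tends to zero as $R\to\infty$. Consequently $\mathbb E\|\nabla F_\varepsilon\|^2$ is bounded. Moreover, for each $\eta>0$ there is a finite-dimensional subspace $\mathcal V\subset\mathcal H$ with $\mathbb E\operatorname{dist}(\nabla F_\varepsilon,\mathcal V)^2\le\eta$ for all small $\varepsilon$.

*Step 3: compactness.* Let $G_\varepsilon$ be the conditional expectation of $F_\varepsilon$ given the variables in $\mathcal V$. The Gaussian Poincaré inequality in the directions orthogonal to $\mathcal V$ gives $\mathbb E(F_\varepsilon-G_\varepsilon)^2\le\eta$.

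The functions $G_\varepsilon-\mathbb EF_\varepsilon$ are bounded in the Sobolev space $W^{1,2}$ of a finite-dimensional Gaussian measure, which embeds compactly in $L^2$. As $\eta$ is arbitrary, $F_\varepsilon-\mathbb EF_\varepsilon$ is precompact in $L^2$ along any sequence $\varepsilon\to0$.

Finally, $F_\varepsilon$ is tight by (4.2), so the means $\mathbb EF_\varepsilon$ are bounded. The lemma follows. ∎

**Proposition 5.2.** There are a deterministic $c\in(0,\infty)$ and a deterministic sequence $\varepsilon_n\to0$ such that almost surely $\ell^{\varepsilon_n}\Rightarrow c\ell_h$ on $\mathbb C$.

*Proof.* By diagonalization, choose a summable sequence $\varepsilon_n$ along which the variables of Lemma 5.1 converge almost surely for all rational $O,O'$ and all integers $T$.

Let $\ell_n^g$ be the length for the field $g$ at scale $\varepsilon_n$, with the kernel truncated at $M=\varepsilon_n^{-1/2}$. Put $\ell_n=\ell_n^h$. By Lemma 2.1(a), almost surely $\ell_n=(1+o(1))\ell^{\varepsilon_n}$ uniformly on bounded sets. After doubling $\Lambda$, almost surely (4.2) holds for $\ell_n$, for each $T$ and all large $n$.

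Together with (I3) and lower semicontinuity, this gives two facts about paths that start in a fixed bounded set.

- **(B)** Paths of bounded $\ell_n$-length stay in a bounded set for large $n$.
- **(E)** For each $\eta'>0$ there is $\eta>0$ such that, for large $n$, paths of $\ell_n$-length at most $\eta$ have Euclidean diameter at most $\eta'$.

*Step 1: the limit metric.* The distances $\ell_n(O,O')$ are bounded for large $n$. By (B), they eventually equal $\ell_n(O,O'\cup\partial B_T)$ for a suitable $T$, so they converge. Interposing rational discs shows that
$$d(z,w):=\sup_s\liminf_n\ell_n(B_s(z),B_s(w))=\sup_s\limsup_n\ell_n(B_s(z),B_s(w)).$$
This means that $\ell_n(\cdot,\cdot)\to d$ in the lsc topology. In particular there are *recovery paths*, whose endpoints tend to $z$ and $w$ and whose $\ell_n$-lengths tend to $d(z,w)$. By (4.2),
$$\Lambda^{-1}D_h\le d\le\Lambda D_h. \tag{5.2}$$

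Suppose that $x,y,z$ are distinct and that $d(x,y)$ and $d(y,z)$ are finite. Then $y$ is nonsingular. By Lemma 3.5, the two recovery paths can be joined by a circuit about $y$ of arbitrarily small length. So $d$ satisfies the triangle inequality, and it is a lower semicontinuous metric. Let $\ell_d$ be its length.

*Step 2: convergence of lengths.* Let $f$ be any continuous function. Then $\ell_n^{h+f}=e^{\xi f_n}\ell_n$, where $f_n\to f$ locally uniformly. Put $\lambda=e^{\xi f}\ell_d$. We claim that
$$\ell_n^{h+f}\Rightarrow\lambda\quad\text{on }\mathbb C. \tag{5.3}$$
By Lemma 3.1, (3.1) and (5.2), it suffices to show that every test triple satisfies
$$\lambda(\bar X,\bar Y;\bar V)\le\liminf_n\ell_n^{h+f}(X,Y;V),\qquad\limsup_n\ell_n^{h+f}(X,Y;V)\le\lambda(X,Y;V). \tag{5.4}$$

For the first inequality, consider, along any subsequence, paths $P_n$ in a bounded set with $\ell_n(P_n)\to v<\infty$. Parametrize them on $[0,1]$ at constant $\ell_n$-speed. By (E) and Arzelà–Ascoli, a further subsequence converges uniformly to a path $P$. The lsc convergence gives $d(P(t),P(t'))\le v|t-t'|$. Therefore
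$$\lambda(P)\le v\int_0^1e^{\xi f(P(t))}dt=\lim_n\ell_n^{h+f}(P_n).$$
This proves the first inequality. Applied with $f=0$ to recovery paths, which are bounded by (B), it also shows that $d$ is a length metric.

For the second inequality, let $P$ be a path from $X$ to $Y$ in $V$ of finite $\ell_d$-length. Cut it at points $z_0,\dots,z_m$ into pieces of $\ell_d$-length at most $\eta$, and discard pieces whose endpoints coincide. Replace each remaining piece by a recovery path. For small $\eta$ and large $n$, (E) shows that these paths have small diameter and lie in $V$.

Join consecutive paths by circuits from Lemma 3.5, chosen inside $V$ and of total $\ell_n^{h+f}$-length at most $\eta$. The upper limit in $n$ of the resulting length is at most
$$(1+o_\eta(1))\sum_ie^{\xi f(z_i)}d(z_{i-1},z_i)+\eta\le(1+o_\eta(1))\lambda(P)+\eta.$$
Letting $\eta\to0$ proves (5.4).

*Step 3: the axioms.* For a distribution $g$, define $\tilde D_g$ by the left side of (3.3), with $U=\mathbb C$ and the lengths $\ell_n^g$. This function is lower semicontinuous. It is measurable in $g$, being determined by countably many distances between rational discs inside the balls $B_T$, $T\in\mathbb N$. Use the Euclidean metric instead if the mollifications of $g$ are not continuous, or if the formula does not give a metric.

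By (5.3) and Lemma 3.6, almost surely
$$\tilde D_{h+f}(z,w)=(e^{\xi f}\ell_d)(z,w)\qquad\text{for all continuous }f\text{ and all }z,w. \tag{5.5}$$
In particular $\tilde D_h=d$. Paths of small length have small Euclidean diameter, locally uniformly. So at small distances, $\tilde D_{h+f}(z,w)=(1+o(1))e^{\xi f(z)}d(z,w)$. The length associated with $\tilde D_{h+f}$ is therefore $e^{\xi f}\ell_d$. This gives properties 1 and 3 of (I1).

By Lemma 3.6, the internal metric on $U$ is given by the left side of (3.3). This is a measurable function of $(h+f)|_U$, because the rescaled truncated kernels have range $\sqrt{\varepsilon_n}\to0$. This gives property 2. The tightness condition in (I2) follows from (5.2).

It remains to check property 4. Fix $z$ and choose $z_n\in\varepsilon_n\mathbb Z^2$ with $z_n\to z$. The fields $\tau_wh=h(\cdot+w)-h_1(w)$ all have the law of $h$, and $\tau_{z_n}h\to\tau_zh$ as distributions. For disjoint rational discs, let $\Phi_n(g)=\ell_n^g(O,O')$, and let $\Phi$ be its limit, defined for almost every $g$ under the law of $h$.

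By equality of laws, $\Phi_n(\tau_{z_n}h)-\Phi(\tau_{z_n}h)\to0$ in probability. Also $\Phi(\tau_{z_n}h)\to\Phi(\tau_zh)$ in probability. To see this, approximate $\Phi$ in probability by continuous functions of finitely many test-function pairings, and use equality of laws again.

Thus along a subsequence, almost surely $\ell_n^{\tau_{z_n}h}(\cdot,\cdot)\to\tilde D_{\tau_zh}$ in the lsc topology. On the other hand,
$$\ell_n^{\tau_{z_n}h}(\cdot,\cdot)=e^{-\xi h_1(z_n)}\ell_n(\cdot+z_n,\cdot+z_n)\to e^{-\xi h_1(z)}\tilde D_h(\cdot+z,\cdot+z).$$
The two limits agree. Applying (5.5) to both $h$ and $\tau_zh$ now gives property 4 for every GFF plus a continuous function.

Hence $\tilde D$ is a weak LQG metric. By (I2), $d=cD_h$ for a deterministic $c\in(0,\infty)$. The proposition follows from (5.3) with $f=0$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Take $c$ and $\varepsilon_n$ from Proposition 5.2. Choose $q\ge60$ with $q\zeta/17-2\ge p$, and let $K_0=K_0(q,\delta)$ be as in Proposition 4.1. For some large $n$, with probability at least $1-K_0^{-q}$,
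$$\ell^{\varepsilon_n}\preceq_1(1+\delta)c\ell_h\quad\text{and}\quad c\ell_h\preceq_1(1+\delta)\ell^{\varepsilon_n}\qquad\text{on }B_{3K_0}.$$
By (2.1), this is the hypothesis of Proposition 4.1 with $s_0=1/\varepsilon_n$, for both orders of the pair. We obtain (1.1) with probability $1-O(\varepsilon^p)$, with $(1+\delta)^2$ in place of $1+\delta$. Since $\delta$ is arbitrary, the first assertion follows.

Borel–Cantelli gives the almost sure assertion along $\varepsilon=1/n$. In the continuum scheme, apply this with $\delta/2$ and $\zeta/2$, and use Lemma 2.1(b) for the intermediate values of $\varepsilon$. ∎

The next lemma lets the weight and the mollification scale vary with position.

**Lemma 6.1.** Almost surely the following holds. Let $f$ be continuous on an open set $U$, and let $\lambda^\varepsilon$ be lengths. Suppose that for each compact $W\subset U$ and each $w\in W$ there is $\varepsilon'=\varepsilon'(\varepsilon,w)\le C_W\varepsilon$ such that
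$$\lambda^\varepsilon=(1+o(1))\,e^{\xi f(w)}\ell^{\varepsilon'}\quad\text{on paths in }B_{3\varepsilon^{1/4}}(w),$$
uniformly in $w\in W$. In the lattice scheme, require $\varepsilon'=\varepsilon$. Then $\lambda^\varepsilon\Rightarrow ce^{\xi f}\ell_h$ on $U$.

*Proof.* Choose $s=4^{-j}\in[\sqrt\varepsilon,4\sqrt\varepsilon)$ and $K=2^j$, so that $r=Ks<2\varepsilon^{1/4}$. Apply Theorem 1 with $\zeta=1/4$. For small $\varepsilon$, on every $\overline{B_r(w)}$ with $w\in W$,
$$\lambda^\varepsilon\preceq_s(1+\delta)ce^{\xi f}\ell_h\quad\text{and}\quad ce^{\xi f}\ell_h\preceq_s(1+\delta)\lambda^\varepsilon.$$
The event $\mathcal R_j$ holds for large $j$, so Lemma 3.4(a) applies on $W$. Its resolution $2r$ tends to $0$, and its loss $\kappa$ tends to $1$. ∎

### Proof of Theorem 2

The functions $f^\varepsilon$ are uniformly bounded and converge locally uniformly to $f$. Lemma 6.1 therefore gives $\ell^\varepsilon_{h+f}\Rightarrow ce^{\xi f}\ell_h$ on $\mathbb C$.

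*Part (a).* Shadows of near-minimal $D_{h+f}$-paths give the upper bound. For the lower bound, consider paths of bounded $\ell^\varepsilon_{h+f}$-length with converging endpoints. By (1.1) and (I3), they stay in a bounded set. Shadow them and use lower semicontinuity of $D_{h+f}$.

*Part (b) for nondegenerate sets.* The lower bound follows from (a) and compactness. For the upper bound, take $z\in E$ and $w\in E'$ with $D_{h+f}(z,w)<\infty$; if there are none, there is nothing to prove. Lemma 3.5 gives small circuits about $z$ and $w$ of arbitrarily small $\ell^\varepsilon_{h+f}$-length. They meet $E$ and $E'$ respectively. For small $\varepsilon$ they also meet the recovery paths from (a). Hence
$$\limsup_{\varepsilon\to0}\ell^\varepsilon_{h+f}(E,E')\le cD_{h+f}(z,w).$$

*Part (b) for points.* The lower bound is unchanged. If $E=\{z\}$ with $z\in S$, the upper bound also requires joining $z$ cheaply to the small circuit about it. Let $0<a<Q$ and $0<\zeta<\xi(Q-a)$, and suppose that
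$$h^\varepsilon\le a\log(1/\varepsilon)\quad\text{on }B_{3\varepsilon^{1-\zeta}}(z). \tag{6.1}$$
Choose a nonconstant path from $z$ of small $\ell_h$-length, and take the annulus in Lemma 3.5 so small that this path crosses it. For small $\varepsilon$, the shadow given by (1.1) meets the circuit and starts within $2\varepsilon^{1-\zeta}$ of $z$. By (6.1), its starting point can be joined to $z$ by a segment, or to the nearest vertex by a grid path, at cost $O(\varepsilon^{\xi(Q-a)-\zeta})=o(1)$.

It remains to verify (6.1). Take $a=Q/2$ and require also $\zeta<a^2/4$. Apply Lemma 2.1(c) at dyadic $t$, with a union bound over $O(t^{-2\zeta})$ discs. By Borel–Cantelli, for each fixed $z$, almost surely (6.1) holds for all small $\varepsilon$.

*Part (c).* If $Q>2$, take $a\in(2,Q)$. A union bound over $O(t^{-2})$ discs gives (6.1) for all $z\in B_T$ simultaneously, for all small $\varepsilon$. In this phase $D_h$ is continuous [DDDF, GM1]. So if $z_\varepsilon\to z$, the short path in the preceding argument may start at $z_\varepsilon$. It follows that $\ell^\varepsilon_{h+f}(z_\varepsilon,w_\varepsilon)\to cD_{h+f}(z,w)$ whenever $(z_\varepsilon,w_\varepsilon)\to(z,w)$. This is local uniform convergence. ∎

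### Proof of Theorem 3

Take the continuum scheme with $\rho(dw)=\pi^{-1}e^{-|w|^2}dw$. Then
$$\ell^\varepsilon(\cdot,\cdot)=\big(\varepsilon^{\xi Q-1}\mathfrak a_\varepsilon\big)\cdot\mathfrak a_\varepsilon^{-1}D_h^\varepsilon .$$
The left side tends to $cD_h$ by Theorem 2, and $\mathfrak a_\varepsilon^{-1}D_h^\varepsilon\to D_h$ in probability by (I1). Almost surely $D_h$ takes some value in $(0,\infty)$. So every subsequential limit of $\varepsilon^{\xi Q-1}\mathfrak a_\varepsilon$ in $[0,\infty]$ equals $c$. ∎

### Proof of Theorem 4

We first claim that almost surely, for each $T$, all small $t$, all $w\in B_T$ and all mean-zero $\chi\in C_c^\infty(B_2)$,
$$\Big|\int h(w+tv)\chi(v)\,dv\Big|\le\log(1/t)\,\|\chi\|_{C^1}. \tag{6.2}$$
Let $N(x,t_0)$ be the supremum of $|\int h(x+t_0v)\chi(v)dv|$ over mean-zero $\chi\in C_c^\infty(B_5)$ with $\|\chi\|_{C^1}\le1$. It is finite because $h\in H^{-1}_{\rm loc}$. Its law does not depend on $(x,t_0)$, and it has Gaussian tails by Fernique's theorem. A union bound over $x\in t_0\mathbb Z^2\cap B_{T+1}$, and Borel–Cantelli over dyadic $t_0$, give (6.2) for $t\in[t_0,2t_0]$.

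Work on the event where (6.2) and Lemmas 3.6 and 6.1 hold. This event does not depend on $\phi$ or $f$.

Let $g=(h+f)\circ\phi+Q\log|\phi'|$, and put $\lambda^\varepsilon(P)=\ell_g^\varepsilon(\phi^{-1}\circ P)$. This is defined on each compact subset of $U'$ for small $\varepsilon$. The function $\log|\phi'|$ is harmonic and $\rho$ is radial. So the density of $\lambda^\varepsilon$ at $w=\phi(z)$ is
$$(\varepsilon|\phi'(z)|)^{\xi Q-1}\exp\Big(\xi\int(h+f)(\phi(z+\varepsilon u))\rho(u)\,du\Big).$$

Let $w_0=\phi(z_0)$ range over a compact subset of $U'$, let $|w-w_0|<3\varepsilon^{1/4}$, and set $\varepsilon'=\varepsilon|\phi'(z_0)|$. The map
$$u\mapsto(\phi(z+\varepsilon u)-w)/\varepsilon'$$
is within $O(\varepsilon^{1/4})$ of a rotation in $C^2(B_2)$. The push-forward $\tilde\rho$ of $\rho$ under this map therefore has mass one, is supported in $B_2$, and satisfies $\|\tilde\rho-\rho\|_{C^1}=O(\varepsilon^{1/4})$. Applying (6.2) to $\tilde\rho-\rho$ gives
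$$\int h(\phi(z+\varepsilon u))\rho(u)\,du=h^{\varepsilon'}(w)+O\big(\varepsilon^{1/4}\log(1/\varepsilon)\big).$$

Thus $\lambda^\varepsilon=(1+o(1))e^{\xi f(w_0)}\ell^{\varepsilon'}$ on $B_{3\varepsilon^{1/4}}(w_0)$, uniformly in $w_0$. Lemma 6.1 gives $\lambda^\varepsilon\Rightarrow ce^{\xi f}\ell_h$ on $U'$. Since $\phi$ is a homeomorphism, Lemma 3.6 yields
$$\mathbf D_g^U(z,w)=(e^{\xi f}\ell_h)(\phi(z),\phi(w);U')\qquad\text{for all }z,w\in U.$$
Taking $\phi$ to be the identity gives the remaining equality. ∎
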